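# Essential singularities at the first-order transitions of the planar Ising and Potts models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask whether the pressure of a pure phase can be continued analytically through a first-order transition. For the Ising model, Isakov showed in 1984 that it cannot when the temperature is low enough. We prove this on $\mathbb Z^2$ at every temperature below the critical one. We also show that the $k$-th derivative of the pressure at field $h=0+$ equals $(-1)^k\,k!^2\,(\Gamma+o(1))^{-k}$, where $\Gamma/|h|$ is the free energy of the critical droplet, as droplet theory predicts. For the planar Potts model we exclude analytic continuation from either side of the transition, for every $q>4$. These results come from a criterion in terms of the global minimisers of a large deviation rate function. No cluster expansion is used.

## 1 Introduction and main results

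### 1.1 Background

In mean-field theory a pure phase is a global minimiser of an analytic rate function. When the external field crosses a first-order transition, this minimiser survives as a local one, and its pressure continues analytically into a metastable branch. Andreev [2], Fisher [8] and Langer [16] argued that short-range systems behave differently. Rare large droplets of the competing phase should create an essential singularity, with Taylor coefficients governed by the free energy of the critical droplet.

Kunz and Souillard [15] found such a singularity in percolation, where the Taylor coefficients are moments of the cluster size. In spin systems the coefficients are cumulants, and cancellations must be ruled out. Isakov [14] achieved this for the Ising model in dimension $d\ge2$ at sufficiently low temperature, and showed that the $k$-th derivative grows like $k!^{d/(d-1)}$ up to exponential factors. Friedli and Pfister [9] extended the absence of analytic continuation to two-phase Pirogov–Sinai models. These proofs rest on low-temperature contour expansions.

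For the planar Ising model, Schonmann and Shlosman [19] described metastability at all subcritical temperatures and obtained a smooth continuation of the equilibrium states. Isakov's theorem is expected to hold in this whole range, but to our knowledge this has remained open. We prove it here, and identify the exponential factor.

Our strategy has a parallel in another problem. Den Hollander, Redig and van Zuijlen [11] study mean-field spins that perform independent Brownian motions. They show that the evolved system is singular (non-Gibbs) exactly when a tilted rate function for the magnetisation has several global minimisers. Their proof isolates an extreme minimiser by a perturbation that vanishes in the thermodynamic limit. It also treats the observed magnetisation as two layers, a hidden value and Brownian noise.

Our treatment of the pressure resembles this scheme. Our criterion for a singularity is again the presence of several global minimisers. We isolate the smallest one by a bound on cluster sizes that disappears in the limit. The magnetisation of the resulting system has two layers, a large droplet and nearly Gaussian noise, and we recover the Taylor coefficients by running the Brownian evolution backwards. The lattice estimates that this requires have no counterpart in [11].

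### 1.2 Outline

Section 1.3 introduces a class of models that contains both applications. Section 1.4 states the general theorems, and Section 1.5 specialises them to the Ising and Potts models. Examples and a discussion follow in Sections 1.6 and 1.7. Section 2 compares a torus with the infinite system. Sections 3–5 prove the general theorems, and Appendix A checks their hypotheses for the two models.

### 1.3 Cluster gases, pressure, rate function

In this section we define the models (Definition 1.1) and their pressure (Lemma 1.2).

Let $f\in\{1,2\}$ and $\mathbb S=\mathbb Z^2\times\{1,\dots,f\}$. The first coordinate of a site is its *position*. Distances and diameters refer to positions and use the supremum norm. Let $\Lambda_L$ be the set of sites with position in $\{1,\dots,L\}^2$.

Fix a symmetric, translation-invariant adjacency relation on $\mathbb S$ under which adjacent sites are at distance at most $1$. A *configuration* is a finite set $\omega\subset\mathbb S$, and its *clusters* are its connected components. Given positive weights $W(\omega)$, a finite $D\subset\mathbb S$ and $s\in\mathbb R$, put
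$$
\Xi_D(s)=\sum_{\omega\subset D}W(\omega)e^{s|\omega|},\qquad 
\mu_{D,s}(\omega)=\frac{W(\omega)e^{s|\omega|}}{\Xi_D(s)}\quad(\omega\subset D),\qquad \mu_D=\mu_{D,0}.
$$
Throughout, $c$ and $C$ are positive constants that depend only on $W$ and may change from line to line.

**Definition 1.1.** A translation-invariant weight $W$ is a *cluster gas* when:

- **(W1)** $W(\omega)$ is the product of the weights of the clusters of $\omega$.
- **(W2)** $W(\omega\cup\omega')\,W(\omega\cap\omega')\ge W(\omega)\,W(\omega')$ for all $\omega,\omega'$.
- **(W3)** Adding one site to $\omega$ changes $\log W(\omega)$ by at most $C$.
- **(W4)** $\mu_D(x\text{ lies in a cluster of diameter}\ge n)\le Ce^{-cn}$ for all $D$, $x$ and $n$.

**Lemma 1.2.** *The pressure $\psi(s)=\lim_{L\to\infty}L^{-2}\log\Xi_{\Lambda_L}(s)$ exists and is convex. There is a constant $C_0$ such that*
$$
|\log\Xi_{\Lambda_L}(s)-L^2\psi(s)|\le C_0L\qquad(|s|\le1,\ L\ge1).\tag{1.1}
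$$

The rate function for the density $|\omega|/L^2$ is the Legendre transform
$$
I(r)=\sup_{s\in\mathbb R}\,[\,sr-\psi(s)+\psi(0)\,].
$$
Its global minimisers form the interval $[\rho,\rho']$, where $\rho=\psi'(0-)$ and $\rho'=\psi'(0+)$.

### 1.4 Taylor coefficients and global minimisers

In this section we bound the derivatives of $\psi$ from above (Theorem 1.3) and from below (Theorem 1.4), and then determine their growth (Theorem 1.5). In all three theorems $W$ is a cluster gas.

**Theorem 1.3.** *The pressure is infinitely differentiable on $(-\infty,0]$, with one-sided derivatives at $0$. There is a $B<\infty$ such that $|\psi^{(k)}(s)|\le B^kk!^2$ for all $s\le0$ and $k\ge1$.*

Write $d_k=\psi^{(k)}(0-)$. The order $k!^2$ is attained whenever phases coexist.

**Theorem 1.4.** *If $I$ has more than one global minimiser, then*
$$
\limsup_{k\to\infty}\big(|d_k|/k!^2\big)^{1/k}>0 .
$$
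*In particular, the Taylor series of $\psi$ at $0-$ diverges, and $\psi|_{(-\infty,0)}$ has no analytic continuation to a neighbourhood of $0$.*

When the cost of a droplet is known, the signs and the exponential rate follow.

**Theorem 1.5.** *Suppose there is an $a\in(0,\infty)$ such that, for all sufficiently small $\epsilon>0$,*
$$
\lim_{L\to\infty}\frac1L\log\mu_{\Lambda_L}\big(|\omega|\ge(\rho+\epsilon)L^2\big)=-a\sqrt\epsilon .\tag{1.2}
$$
*Then $d_k>0$ for all large $k$, and $\lim_{k\to\infty}(d_k/k!^2)^{1/k}=4/a^2$.*

### 1.5 The Ising and Potts models

In this section we state the two applications, which are proved in Appendix A.

Let $p(h)$ be the pressure of the nearest-neighbour Ising model on $\mathbb Z^2$ with Boltzmann weight $\exp(\beta\sum_{x\sim y}\sigma_x\sigma_y+h\sum_x\sigma_x)$. For $\beta>\beta_c=\frac12\log(1+\sqrt2)$, let $m^*$ be the spontaneous magnetisation and $\tau$ the surface tension, with the factor $\beta$ included. Let $w$ be the minimum of $\int_{\partial V}\tau(n)\,d\ell$ over regions $V$ of unit area. Put
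$$
\Gamma=\frac{w^2}{8m^*},\qquad\text{so that}\qquad \max_{v>0}\,\big[\,w\sqrt v-2m^*|h|\,v\,\big]=\frac{\Gamma}{|h|}.
$$

**Theorem 1.6.** *For every $\beta>\beta_c$ we have $(-1)^kp^{(k)}(0+)>0$ for all large $k$, and*
$$
\lim_{k\to\infty}\left(\frac{|p^{(k)}(0+)|}{k!^2}\right)^{1/k}=\frac1\Gamma .
$$
*Consequently, $p|_{(0,\infty)}$ has no analytic continuation through $h=0$.*

Let $P(\beta)$ be the pressure of the $q$-state Potts model on $\mathbb Z^2$, with weight $\exp(\beta\sum_{x\sim y}\mathbf 1\{\sigma_x=\sigma_y\})$. For non-integer $q$, use the random-cluster model.

**Theorem 1.7.** *Let $q>4$. At $\beta=\log(1+\sqrt q)$ the function $P$ has one-sided derivatives of all orders, and both one-sided Taylor series diverge. Hence neither the ordered nor the disordered branch continues analytically through the transition.*

### 1.6 Examples

**Example 1.8. [The Ising constant]** We have $m^*=(1-\sinh^{-4}2\beta)^{1/8}$, and the Wulff shape is [3]
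$$
\mathcal W=\{x\in\mathbb R^2:\ \cosh x_1+\cosh x_2\le\cosh2\beta\,\coth2\beta\}.
$$
Since $w=2|\mathcal W|^{1/2}$, the constant in Theorem 1.6 is explicit: $\Gamma=|\mathcal W|/(2m^*)$.

**Example 1.9. [A unique minimiser]** For $f=1$ and small $v>0$, the weight $W(\omega)=v^{|\omega|}$ is a cluster gas with analytic pressure $\log(1+ve^s)$. So the assumption on $I$ in Theorem 1.4 cannot be dropped.

### 1.7 Discussion

**1.** The argument is two-dimensional, and we prove nothing for $d\ge3$. A torus of side $L$ reproduces the pressure up to an error $e^{-cL}$, while a droplet of diameter $R$ has probability about $e^{-CR^{d-1}}$. Only for $d=2$ is the error smaller when $L$ is a large multiple of $R$.

**2.** The constant $\Gamma$ also determines the lifetime of the metastable state in [19]. Theorem 1.6 thus confirms, to exponential accuracy, Langer's link between nucleation and the equilibrium pressure. We do not obtain the predicted power-law prefactors. For the Potts model our lower bound holds only along a subsequence, and a version of (1.2) would remove this restriction.

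**3.** Several ingredients are classical. Suppressing large droplets on a torus is standard in the theory of finite-size scaling [4]. Reading large derivatives off surface-order tails goes back to [15] and [14]. Smoothness of the Ising pressure at $0+$ is known [17, 19]. Our contribution is to pass from real finite-size estimates to derivatives of all orders by doubling the torus (Section 3), and then to compare cumulants with moments on a torus whose side is proportional to the order of the derivative (Sections 4 and 5).

## 2 Finite-size estimates

Section 2.1 treats subsets of the plane, and Section 2.2 treats the torus.

### 2.1 The plane

*Proof of Lemma 1.2.* By (W3), removing one site from $D$ changes $\log\Xi_D(s)$ by a bounded amount, locally uniformly in $s$. Tile $\Lambda_{nL}$ by $n^2$ translates of $\Lambda_L$, and remove the last row and column of each tile. The remaining pieces are mutually non-adjacent, so the partition function factorises by (W1). Hence
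$$
|\log\Xi_{\Lambda_{nL}}(s)-n^2\log\Xi_{\Lambda_L}(s)|\le Cn^2L\qquad(|s|\le 1),
$$
and likewise on any bounded interval. Changing the side of the large box by less than $L$ alters $O(nL^2)$ sites. Letting $n\to\infty$ gives the existence of the limit and (1.1). A limit of convex functions is convex. ∎

By (W2), each $\mu_{D,s}$ satisfies the FKG inequality [10, Chapter 2]. Therefore $\mu_{D,s}$ is stochastically increasing in $D$ and in $s$. In particular, (W4) holds for all $s\le0$ with the same constants.

For $A\subset\mathbb S$, let $\omega^A$ be the union of the clusters that meet $A$. Let $\bar\xi$ denote $\xi$ together with its adjacent sites. By (W1), under $\mu_{D,s}$,
$$
\text{given }\omega^A=\xi,\text{ the remainder }\omega\setminus\xi\text{ has law }\mu_{D\setminus(A\cup\bar\xi),\,s}.\tag{2.1}
$$

**Lemma 2.1.** *For $s\le0$, the limit $\pi_s(x)=\lim_{D\uparrow\mathbb S}\mu_{D,s}(x\in\omega)$ exists and is at least $\mu_{D,s}(x\in\omega)$ for every $D$. If $D$ contains all sites within distance $n$ of $x$, then*
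$$
\pi_s(x)-\mu_{D,s}(x\in\omega)\le Ce^{-cn}.
$$
*Moreover, $\psi'(s)=\sum_{i=1}^f\pi_s((0,i))$ for $s\le0$, with the left derivative taken at $0$.*

*Proof.* The first claim follows from monotonicity in $D$. Let $U$ be the set of sites within distance $n$ of $x$, and let $D'\supset U$. Apply (2.1) to $\mu_{D',s}$ with $A=\mathbb S\setminus U$. The remainder is dominated by $\mu_{U,s}$, and $x\in\omega^A$ has probability at most $Ce^{-cn}$. So
$$
\mu_{D',s}(x\in\omega)\le\mu_{U,s}(x\in\omega)+Ce^{-cn},
$$
which gives the second claim. It follows that $L^{-2}\frac{d}{ds}\log\Xi_{\Lambda_L}(s)$ converges to $\sum_i\pi_s((0,i))$ uniformly in $s\le0$. This gives the last claim. ∎

### 2.2 The torus

Let $\mathbb T_L=(\mathbb Z/L\mathbb Z)^2\times\{1,\dots,f\}$ with $L\ge20$. Let $\mathcal S_L$ be the event that all clusters have diameter at most $L/10$. On $\mathcal S_L$ every cluster lifts to the plane, and we define $W(\omega)$ as the product of the weights of the lifts. Put
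$$
\psi_L(s)=L^{-2}\log\sum_{\omega\subset\mathbb T_L,\ \omega\in\mathcal S_L}W(\omega)e^{s|\omega|}.
$$
Let $\nu_{L,s}$ be the corresponding probability measure, and let $\nu_L=\nu_{L,0}$. The restriction to $\mathcal S_L$ selects the smallest minimiser $\rho$.

A *cross* is the set of sites whose position lies in a given row or a given column. We identify its complement with $\Lambda_{L-1}$.

**Lemma 2.2.** *Let $s\le0$.*

**(a)** *Let $A\subset\mathbb T_L$ contain a cross. Under $\nu_{L,s}$, given $\omega^A=\xi$, the remainder has law $\mu_{D,s}(\,\cdot\mid\mathcal S_L)$ with $D=\mathbb T_L\setminus(A\cup\bar\xi)$. Moreover, $\mu_{D,s}(\mathcal S_L)\ge1-Ce^{-cL}$.*

**(b)** $|\psi_L'(s)-\psi'(s)|\le Ce^{-cL}$.

*Proof.* The first part of (a) follows as in (2.1). The second follows from (W4) and a union bound.

For (b), fix a site $x$ and let $A$ be a cross at distance at least $L/2-1$ from $x$. The set $\bar\xi$ stays within distance $L/10+1$ of $A$, so $D$ contains all sites within distance $L/4$ of $x$. By (a) and Lemma 2.1, $|\nu_{L,s}(x\in\omega)-\pi_s(x)|\le Ce^{-cL}$. Sum over $x$ and divide by $L^2$. ∎

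## 3 Proof of Theorem 1.3

We prove a stronger statement, which is also needed in Sections 4 and 5.

**Proposition 3.1.** *The pressure is infinitely differentiable on $(-\infty,0]$. There are constants $B,c_*>0$ and a power of two $L_0$ such that, with $\mathcal L=\{L_0,2L_0,4L_0,\dots\}$,*
$$
|\psi^{(k)}(s)|\le B^kk!^2,\qquad|\psi_L^{(k)}(s)-\psi^{(k)}(s)|\le B^kk!^2e^{-c_*L}\qquad(k\ge1,\ s\le0,\ L\in\mathcal L).\tag{3.1}
$$

*Proof.* We use the two-constants theorem [18, Section 4.3] in the following form. There is a universal $\alpha\in(0,1)$ such that, if $H$ is analytic on the disc $|z|\le r$, with $|H|\le M$ there and $|H|\le m\le M$ on $[-r,0]$, then $|H|\le m^\alpha M^{1-\alpha}$ on $|z|\le r/2$.

Fix $s\le0$. No constant below depends on $s$. Put $G_L(z)=\nu_{L,s}(e^{z|\omega|})$. This function is entire, and $|G_L(z)|\le e^{2L^2|z|}$. Let $L_0$ be a large power of two, and let $\delta=1/(8L_0)$.

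**Step 1: Doubling the torus.** Put $H=G_{2L}-G_L^4$. For $z\in[-1,0]$, both terms lie in $(0,1]$. By Lemma 2.2(b), both have logarithm $4L^2[\psi(s+z)-\psi(s)]+O(L^2e^{-cL})$. Hence $|H|\le Ce^{-cL}$ on $[-1,0]$, with constants independent of $L_0$. Also $|H|\le2e^{8\delta L}$ on $|z|\le\delta/L$. Therefore
$$
|H(z)|\le2C^\alpha e^{-(\alpha c-8\delta)L}\qquad\big(|z|\le\delta/(2L),\ L\in\mathcal L\big).\tag{3.2}
$$

**Step 2: A zero-free disc.** We show by induction on $L\in\mathcal L$ that $G_L=\exp(L^2g_L)$ on $|z|\le\delta/L$, where $g_L$ is analytic and $|g_L(z)|\le5|z|$.

For $L=L_0$ we have $|z||\omega|\le1/4$ on this disc. So $|G_L-1|\le e^{2L^2|z|}-1<0.3$, and the principal logarithm gives $|g_{L_0}(z)|\le4|z|$.

Suppose the claim holds up to $L$. Then $|G_L|^{-4}\le e^{10\delta L}$ on $|z|\le\delta/(2L)$. Put $c_1=\alpha c/2$. If $L_0$ is large, then (3.2) gives
$$
|G_{2L}G_L^{-4}-1|\le2C^\alpha e^{-(\alpha c-18\delta)L}\le e^{-c_1L}\le\tfrac12
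$$
on this disc. So we may define $g_{2L}=g_L+(2L)^{-2}\log(G_{2L}G_L^{-4})$, and
$$
|g_{2L}(z)-g_L(z)|\le\frac{e^{-c_1L}}{2L^2}\qquad\big(|z|\le\delta/(2L)\big).\tag{3.3}
$$
The difference vanishes at $0$, so by the Schwarz lemma it is at most $8e^{-c_1L}|z|$. For large $L_0$ we have $8\sum_{L\in\mathcal L}e^{-c_1L}\le1$. Summing the increments gives $|g_{2L}(z)|\le5|z|$, which closes the induction.

**Step 3: Derivatives.** For small real $z$ we have $g_L(z)=\psi_L(s+z)-\psi_L(s)$. Cauchy's estimates give $|\psi_{L_0}^{(k)}(s)|\le5k!(L_0/\delta)^{k-1}$. By (3.3) they also give
$$
|\psi_{2L}^{(k)}(s)-\psi_L^{(k)}(s)|\le k!\Big(\frac{2L}\delta\Big)^ke^{-c_1L}\le k!^2\Big(\frac6{c_1\delta}\Big)^ke^{-2c_1L/3},
$$
where we used $x^k\le k!\,e^x$ with $x=c_1L/3$. Thus every derivative of $\psi_L$ converges uniformly on $(-\infty,0]$ along $\mathcal L$. Since $\psi_L'\to\psi'$, the pressure is smooth there. Summing over $\mathcal L$ gives (3.1) with $c_*=c_1/2$ and a suitable $B$. ∎

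In the rest of the paper $L\in\mathcal L$, and
$$
X=|\omega|-\nu_L(|\omega|)=|\omega|-\rho L^2+o(1).
$$
Note that $|X|\le2L^2$. Under $\nu_L$, the cumulants of $X$ are $\kappa_1=0$ and $\kappa_j=L^2\psi_L^{(j)}(0)$ for $j\ge2$.

Given a constant $K\ge10$ and a large integer $k$, we take $L$ to be the element of $\mathcal L$ in $[Kk,2Kk)$. Then (3.1) gives
$$
|L^{-2}\kappa_j-d_j|\le(Be^{-c_*K})^j\,j!^2\qquad(2\le j\le k).\tag{3.4}
$$

## 4 Proof of Theorem 1.4

We first show that a second minimiser forces large moments. We then show that small Taylor coefficients would force small moments.

**Lemma 4.1.** *If $\Delta=\rho'-\rho>0$, then there is a $b_0>0$ such that $\nu_L(|X|^k)\ge(b_0k^2)^k$ for all large $k$ and all $L\ge10k$.*

*Proof.* Let $Q$ be a translate of $\Lambda_k$, and let $N=|\omega\cap Q|$. Put $u=(4C_0+2)/\Delta$. By convexity, $\psi(s)-\psi(0)\ge\rho's$ for $s\ge0$. For $k\ge u$, the bound (1.1) with $s=u/k$ gives
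$$
e^{\rho'uk-2C_0k}\le\mu_Q(e^{uN/k})\le e^{(\rho+\Delta/2)uk}+e^{2uk}\mu_Q\big(N\ge(\rho+\Delta/2)k^2\big).
$$
The first term on the right is $e^{-k}$ times the left-hand side. By Lemma 2.1, $\mu_Q(N)\le\rho k^2$. Hence
$$
\mu_Q\big(N-\mu_Q(N)\ge\Delta k^2/2\big)\ge e^{-Ck}.\tag{4.1}
$$

Place $Q$ in the torus, and let $E$ be the event that $\omega$ has no site at distance exactly $1$ from $Q$. There are $O(k)$ such sites, and deleting sites preserves $\mathcal S_L$. So (W3) gives $\nu_L(E)\ge e^{-Ck}$.

Given $E$, the configuration in $Q$ has law $\mu_Q$ and is independent of the rest. Thus $X=N+Y$ with $N$ and $Y$ independent. Let $N'$ be an independent copy of $N$. In $L^k$-norms conditional on $E$, Jensen's inequality and the triangle inequality give
$$
\|N-\mu_Q(N)\|_k\le\|N-N'\|_k=\|(N+Y)-(N'+Y)\|_k\le2\|X\|_k .
$$
Together with (4.1), this gives $\nu_L(|X|^k)\ge e^{-Ck}(\Delta k^2/4)^k$. ∎

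*Proof of Theorem 1.4.* Let $b>\limsup_j(|d_j|/j!^2)^{1/j}$. Choose $K$ with $Be^{-c_*K}\le b$. By (3.4), there is a constant $A_b$, independent of $k$, such that
$$
|\kappa_j|\le A_bL^2b^jj!^2\qquad(2\le j\le k).
$$
The number $\nu_L(X^k)/k!$ is the coefficient of $z^k$ in $\exp(\sum_{j=2}^k\kappa_jz^j/j!)$. Hence, for every $r>0$,
$$
\nu_L(X^k)\le k!\,r^{-k}\exp\Big(\sum_{j=2}^k\frac{|\kappa_j|r^j}{j!}\Big).
$$
Take $r=1/(2bk)$. Since $j!\le2k^{j-2}$, the sum is at most $A_bL^2/k^2\le4A_bK^2$. For large even $k$, Lemma 4.1 now gives
$$
(b_0k^2)^k\le e^{4A_bK^2}(2bk^2)^k .
$$
Letting $k\to\infty$, we find $b\ge b_0/2$. So the upper limit is at least $b_0/2$. ∎

## 5 Proof of Theorem 1.5

Section 5.1 transfers (1.2) to the torus and computes the high moments of $X$. Section 5.2 converts these moments into cumulants. Throughout, put
$$
y_*=4/a^2,\qquad\eta=y_*/10 .
$$
The number $y_*$ is the unique global minimiser of the tilted rate function $y\mapsto a\sqrt y-\log y$, and $a\sqrt{y_*}=2$.

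### 5.1 Two lemmas on the torus

**Lemma 5.1.** *There is an $\epsilon_0>0$ such that*
$$
\lim_{L\to\infty}\frac1L\log\nu_L(X\ge\epsilon L^2)=-a\sqrt\epsilon\qquad(0<\epsilon\le2\epsilon_0).
$$

*Proof.* Choose $\epsilon_0$ so small that (1.2) holds on $(0,16\epsilon_0]$, and that $2a\sqrt{\epsilon_0}$ is less than the decay constants $c$ in (W4) and Lemma 2.2(a). Let $0<\gamma<\epsilon/20$.

• **Lower bound.** Let $A$ be a cross, and let $Q$ be a box of side $L/2$ in the middle of its complement. For every value $\xi$ of $\omega^A$, the set $D$ in Lemma 2.2(a) contains $Q$. Consider the events
$$
E_1=\big\{|\omega\cap Q|\ge(\tfrac14\rho+\epsilon+2\gamma)L^2\big\},\qquad E_2=\big\{|\omega\setminus Q|\ge(\tfrac34\rho-\gamma)L^2\big\}.
$$
Given $\xi$, both are increasing in the remainder. For large $L$, together they imply $X\ge\epsilon L^2$. By Lemma 2.2(a), the FKG inequality and $\mu_D(E_1)\ge\mu_Q(E_1)$,
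$$
\nu_L(E_1\cap E_2)\ge\mu_Q(E_1)\,\nu_L(E_2)-Ce^{-cL}.
$$
By translation invariance, $|\omega\setminus Q|$ has mean $\frac34\rho L^2+o(1)$. It is at most $2L^2$, so $\nu_L(E_2)\ge\gamma/4$ for large $L$. By (1.2),
$$
\mu_Q(E_1)=\exp\big(-a\sqrt{\epsilon+2\gamma}\,L+o(L)\big),
$$
which dominates the error term. Let $\gamma\downarrow0$.

• **Upper bound.** Call a cluster *large* if its diameter is at least $\gamma L$. Let $\mathcal B$ be the event that every cross meets a large cluster. On $\mathcal B$, either all rows or all columns meet a large cluster. So there are $n\le1+1/\gamma$ distinct clusters whose diameters $r_i$ satisfy $\sum_i(r_i+1)\ge L$.

Fix sites $x_1,\dots,x_n$ and such numbers $r_1,\dots,r_n$. For each $i$, apply Lemma 2.2(a) with $A$ consisting of $x_1,\dots,x_{i-1}$ and a cross at distance at least $L/2-1$ from $x_i$. If the cluster of $x_i$ differs from those of $x_1,\dots,x_{i-1}$, then it lies in the remainder. By (W4), the conditional probability that this happens with diameter $r_i$ is at most $Ce^{-cr_i}$. We multiply these bounds and sum over the polynomially many choices, to get
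$$
\nu_L(\mathcal B)\le e^{-cL+o(L)},
$$
where $c$ is the constant in (W4).

Off $\mathcal B$, some cross $A$ meets no large cluster, and then $|\omega^A|\le9\gamma L^2$ for large $L$. There are $L^2$ crosses. Lemma 2.2(a) and monotonicity in $D$ give
$$
\nu_L(X\ge\epsilon L^2)\le\nu_L(\mathcal B)+2L^2\mu_{\Lambda_L}\big(|\omega|\ge(\rho+\epsilon-10\gamma)L^2\big).
$$
Apply (1.2) and let $\gamma\downarrow0$. ∎

**Lemma 5.2.** *If $K$ is large enough, then as $k\to\infty$,*
$$
\nu_L\big(X^k;\,X\ge\eta k^2\big)=k!^2\,y_*^k\,e^{o(k)},\tag{5.1}
$$
$$
\nu_L\big(\max\{|X|,\eta k^2\}^k;\,X<\eta k^2\big)\le2(\eta k^2)^k .\tag{5.2}
$$
*The right-hand side of (5.2) is exponentially smaller than that of (5.1).*

*Proof.* By passing to subsequences we may assume that $L/k\to t\in[K,2K]$. Lemma 5.1 gives
$$
\nu_L(X\ge yk^2)=e^{-a\sqrt y\,k+o(k)}\qquad(0<y<2\epsilon_0t^2).
$$
Take $K$ so large that $y_*<\epsilon_0K^2$. The choice $y=y_*$ gives the lower bound in (5.1), because $k!^2=(k/e)^{2k}e^{o(k)}$.

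For the upper bound, cover $[\eta k^2,\epsilon_0L^2]$ by finitely many intervals $[yk^2,(1+\gamma)yk^2]$, with $\gamma>0$ small. Each contributes at most
$$
(1+\gamma)^kk^{2k}e^{-(a\sqrt y-\log y)k+o(k)}\le(1+\gamma)^k\,k!^2y_*^k\,e^{o(k)}.
$$
The range $X\ge\epsilon_0L^2$ contributes at most
$$
(2L^2)^ke^{-a\sqrt{\epsilon_0}L+o(L)}=k^{2k}\big(2t^2e^{-a\sqrt{\epsilon_0}\,t}\big)^ke^{o(k)},
$$
which is negligible when $K$ is large. Letting $\gamma\downarrow0$ proves (5.1).

By (3.1), $\psi_L''\le C$ on $(-\infty,0]$. So $\nu_L(e^{sX})\le e^{CL^2s^2}$ for $s\le0$, and hence
$$
\nu_L(X\le-\eta k^2)\le e^{-c\eta^2k^4/L^2}.
$$
The exponent is of order $k^2$, whereas $|X|^k\le e^{O(k\log k)}$. This proves (5.2). The last claim holds because $\eta<y_*e^{-2}$. ∎

### 5.2 Running the Brownian evolution backwards

Fix $K$ so large that Lemma 5.2 holds and $Be^{-c_*K}\le y_*/2$. Put $\theta=\min\{\eta/(4B),1/3\}$, and define
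$$
T(z)=\sum_{2\le j\le\theta k}\frac{\kappa_jz^j}{j!},\qquad e^{-T(z)}=\sum_{i\ge0}e_iz^i,\qquad P_k(x)=\sum_{i=0}^ke_i\frac{k!}{(k-i)!}\,x^{k-i}.
$$
If $T(z)$ were equal to $vz^2/2$, then $P_k$ would be the backward heat polynomial: its mean at the time-$v$ position of a Brownian motion started at $x$ would be $x^k$. In general, $P_k$ removes the nearly Gaussian layer described by $T$. By construction,
$$
\frac{\nu_L(P_k(X))}{k!}\ \text{ is the coefficient of }z^k\text{ in }\ \nu_L(e^{zX})\,e^{-T(z)}=\exp\Big(\sum_{j>\theta k}\frac{\kappa_jz^j}{j!}\Big),\tag{5.3}
$$
as an identity of power series at $0$.

**Step 1: $P_k$ is positive at the droplet scale.** By (3.1), $|\kappa_j|\le2L^2B^jj!^2$. Put $r=2/(\eta k)$. For $2\le j\le\theta k$ we have $j!\le2(\theta k)^{j-2}$, and also $\theta kBr\le1/2$. Therefore
$$
\sum_{2\le j\le\theta k}\frac{|\kappa_j|r^j}{j!}\le8L^2(Br)^2\le\frac{128B^2K^2}{\eta^2}=:M .
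$$
It follows that $\sum_i|e_i|r^i\le e^M$. Since $k!/(k-i)!\le k^i$,
$$
|P_k(x)|\le e^M\max\{|x|,\eta k^2\}^k\qquad(x\in\mathbb R).\tag{5.4}
$$

Let $x\ge\eta k^2$, so that $k/x\le r/2$. We have $x^{-k}P_k(x)=\sum_{i\ge0}e_i(k/x)^i\,\lambda_i$, where $\lambda_i=\prod_{l=0}^{i-1}(1-l/k)$. These factors satisfy
$$
0\le1-\lambda_i\le\frac{i^2}{2k}\le\frac{2^i}k .
$$
Hence $|x^{-k}P_k(x)-e^{-T(k/x)}|\le e^M/k$. As $|T(k/x)|\le M$, for large $k$ we obtain
$$
P_k(x)\ge\tfrac12e^{-M}x^k\qquad(x\ge\eta k^2).\tag{5.5}
$$
By (5.4), (5.5) and Lemma 5.2, the number $\nu_L(P_k(X))$ is positive for large $k$, and
$$
\nu_L(P_k(X))=k!^2\,y_*^k\,e^{o(k)}.\tag{5.6}
$$

**Step 2: Products of large cumulants are negligible.** Let
$$
y^\sharp=\limsup_{j\to\infty}\big(|d_j|/j!^2\big)^{1/j},\qquad\bar y=\max\{y^\sharp,y_*\}.
$$
Both are finite by Theorem 1.3. By (3.4), $|\kappa_j|\le j!^2\,\bar y^{\,j}e^{o(k)}$ uniformly in $\theta k<j\le k$. Expanding (5.3), we get
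$$
\frac{\nu_L(P_k(X))}{k!}=\frac{\kappa_k}{k!}+\sum_{2\le n\le1/\theta}\frac1{n!}\sum_{\substack{j_1+\dots+j_n=k\\ j_1,\dots,j_n>\theta k}}\ \prod_{i=1}^n\frac{\kappa_{j_i}}{j_i!}.
$$
The double sum has polynomially many terms. In each of them, both $j_1$ and $k-j_1$ exceed $\theta k$, so
$$
\prod_{i=1}^nj_i!\le k!\Big/\binom k{j_1}\le2^{-\theta k}k! .
$$
Thus the double sum is at most $k!\,(2^{-\theta}\bar y)^ke^{o(k)}$ in absolute value. Using (3.4) once more, with $j=k$, we arrive at
$$
\left|\frac{d_k}{k!^2}-\frac{\nu_L(P_k(X))}{L^2\,k!^2}\right|\le(2^{-\theta}\bar y)^k\,e^{o(k)}.\tag{5.7}
$$

**Step 3: Conclusion.** By (5.6) and (5.7), $y^\sharp\le\max\{y_*,2^{-\theta}\bar y\}$. Since $\bar y$ is finite, this forces $\bar y=y_*$. The error in (5.7) is then exponentially smaller than the positive main term. Hence $d_k>0$ for large $k$, and $d_k=k!^2y_*^ke^{o(k)}$. ∎

## Appendix A. The two models as cluster gases

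In this appendix we check the hypotheses of the general theorems, and so prove Theorems 1.6 and 1.7.

**A1. The Ising model.** Take $f=1$ with nearest-neighbour adjacency, and let $\omega$ be the set of minus spins. Put $W(\omega)=e^{-2\beta|\partial\omega|}$, where $\partial\omega$ is the edge boundary. Then $\mu_{D,-2h}$ is the Ising measure in $D$ with plus boundary condition and field $h$. Hence
$$
p(h)=2\beta+h+\psi(-2h),\qquad\rho=\tfrac12(1-m^*).
$$
Properties (W1) and (W3) are immediate. Property (W2) is the submodularity of $|\partial\omega|$.

Property (W4) is known [5], and we recall a proof. By monotonicity it suffices to treat boxes $D$. Couple the spins with the wired random-cluster model [10, Section 1.4]. Edges with disagreeing spins are closed. So a minus cluster of diameter at least $n$ that contains $x$ is surrounded by a connected set of dual-open edges, of some diameter $m\ge n$. This set contains two dual vertices at distance $m$ from each other, both within distance $m+1$ of $x$.

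By duality [10, Section 6.1], the probability that two dual vertices are connected is a free-boundary Ising two-point function at the dual inverse temperature $\beta^*<\beta_c$. It decays exponentially, uniformly in the box [1]. Summing $Cm^4e^{-cm}$ over $m\ge n$ gives (W4).

Finally, we use Ioffe's theorem [12, 13]: for every $\beta>\beta_c$ and every $m<m^*$ sufficiently close to $m^*$, the zero-field measure with plus boundary condition on $\Lambda_L$ satisfies
$$
\lim_{L\to\infty}\frac1L\log\mu_{\Lambda_L}\Big(\sum_{x\in\Lambda_L}\sigma_x\le mL^2\Big)=-w\sqrt{\frac{m^*-m}{2m^*}} .
$$
Since $\sum_x\sigma_x=L^2-2|\omega|$, this is (1.2) with $\epsilon=(m^*-m)/2$ and $a=w/\sqrt{m^*}$. For $k\ge2$ we have $p^{(k)}(0+)=(-2)^kd_k$, and $8/a^2=1/\Gamma$. Theorem 1.6 therefore follows from Theorem 1.5. ∎

**A2. The Potts model.** Take $f=2$, and identify the site $(x,i)$ with the edge from $x$ in the $i$-th coordinate direction. Two edges are adjacent when they share an endpoint. Let $\operatorname{rk}(\omega)$ be the number of vertices covered by $\omega$ minus the number of its clusters, and put
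$$
W(\omega)=q^{|\omega|/2-\operatorname{rk}(\omega)}.
$$
Then $\mu_D$ is the free random-cluster measure on $D$ at the self-dual point. The Fortuin–Kasteleyn expansion gives
$$
P(\beta)=\log q+\psi(s),\qquad s=\log\frac{e^\beta-1}{\sqrt q}.
$$
Properties (W1) and (W3) are immediate. Property (W2) holds because the rank is submodular and $q\ge1$.

Duminil-Copin, Gagnebin, Harel, Manolescu and Tassion [6], building on [7], proved two facts for $q>4$ at the self-dual point. First, under the free infinite-volume measure, the probability that the origin is connected to distance $n$ decays exponentially in $n$. Second, the free and wired infinite-volume measures differ.

The first fact gives (W4) by monotonicity. The second is equivalent to non-differentiability of the pressure [10, Theorem 4.63], that is, to $\rho<\rho'$. By Theorems 1.3 and 1.4, the Taylor series of $\psi$ at $0-$ exists and diverges.

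Planar duality [10, Section 6.1] gives $\psi(s)=2s+\psi(-s)$, so the same holds at $0+$. The change of variable between $s$ and $\beta$ is analytic with an analytic inverse, and therefore preserves divergence. This proves Theorem 1.7. ∎
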